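\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsthm, amssymb, amsmath}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\mcl}{\mathcal}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Ma}{\mathsf{M}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\qs}{q_{\mathrm{st}}}
\newcommand{\qd}{q_{\mathrm{dyn}}}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}

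\numberwithin{equation}{section}

\title[Anchored level-set inequalities and heat kernel bounds]{Anchored level-set inequalities and optimal moment conditions for heat kernel bounds in degenerate environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the level sets of the heat kernel of a stationary environment on $\Z^d$, assuming only that the inverse conductances are integrable. We deduce that in a static environment, the return probability decays diffusively if the inverse conductances have a moment of order $q=1$ when $d\le 6$, and of order $q=\frac{d(d-4)}{4(d-2)}$ when $d\ge 7$. These exponents cannot be lowered; earlier results required $q>d/2$. For the decay of the $L^2$ norm in dynamic environments, we show that the critical exponent is $1\vee\frac{d-2}{4}$. No moment of the conductances themselves is needed. As an application, we prove the quenched invariance principle in every dimension when the conductances and their inverses are integrable.

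\bigskip

\noindent \textsc{MSC 2020:} 60K37, 35K65, 35B65, 60F17.

\medskip

\noindent \textsc{Keywords:} heat kernel, random conductance model, maximal inequality, dynamic random medium.
\end{abstract}

\maketitle

\section{Introduction}

Consider the random walk on $\Z^d$, $d\ge2$, that crosses each edge $e$ at rate $a(e)$, where $a$ is a stationary random field. A basic question is whether there exists a finite random variable $\mcl X$ such that
\begin{equation}
\label{e:goal}
p_t(0,0)\le \frac{\mcl X}{t^{d/2}}\qquad\text{for every } t>0.
\end{equation}
Bounds of this type have been central to proofs of quenched limit theorems since \cite{SS}; see \cite{Bis} for a survey. They can fail, because a site surrounded by weak edges traps the walk \cite{BBHK}. For i.i.d.\ conductances, this effect is studied in detail in \cite{BBHK,Bou}.

Without independence, the natural hypothesis is a moment condition,
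\begin{equation}
\label{e:moments}
\E[a(e)^p]<\infty,\qquad \E[a(e)^{-q}]<\infty .
\end{equation}
Mourrat and Otto \cite{MO} introduced anchored Nash inequalities, and used them to prove \eqref{e:goal} for $a\le1$ and $q>d/2$. (Their exponent $q$ is twice ours.) They also treated time-dependent environments, for which they bound
$$
\mcl E_t:=\sum_{x\in\Z^d}p_{0,t}(0,x)^2 .
$$
Their method was recently extended in \cite{ACSY} to long-range jumps and general speed measures, under the condition $1/p+1/q<2/d$. Moser's iteration gives Harnack inequalities and local limit theorems, see \cite{ADS16}, and \cite{ACS} for dynamic environments. For the walk considered here, the weakest assumption reached in this way is that of Bella and Sch\"affner \cite{BS22}, namely $1/p+1/q<2/(d-1)$ and $q>d/2$. All of these results require $q>d/2$.

\medskip

The purpose of this paper is to find the optimal condition. Define
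\begin{equation}
\label{e:exponents}
\qs=\begin{cases}1&\text{if } 2\le d\le6,\\[2pt] \dfrac{d(d-4)}{4(d-2)}&\text{if } d\ge7,\end{cases}
\qquad\qquad \qd=1\vee\frac{d-2}{4}.
\end{equation}
We show that for static environments, \emph{the condition $\E[a(e)^{-q}]<\infty$ implies \eqref{e:goal} if and only if $q\ge\qs$} (Theorems~\ref{t:static} and \ref{t:sharp}). No assumption on large conductances is needed. For dynamic environments, the bound $\mcl E_t\le\mcl X t^{-d/2}$ holds if $q\ge\qd$ and can fail if $q<\qd$ (Theorems~\ref{t:dyn} and \ref{t:sharp}), with one exception: when $d=6$, our proof at the endpoint $q=1$ needs an extra logarithm. We do not know whether this logarithm is necessary.

These results rest on an inequality for the level sets of the heat kernel, proved in Section~\ref{s:level}. It is anchored in the sense that its constant depends on the starting point. In \cite{MO}, the constant is a maximal function over boxes centred at the origin. We average instead against the heat kernel itself, so that a trap is weighted by the chance that the walk finds it. The resulting maximal function is controlled in the appendix, by stationarity. It is then combined with De Giorgi's truncations and the isoperimetric inequality. The idea of controlling the time spent in traps through the environment seen from the walk appears in \cite{BBHK}, in the i.i.d.\ setting.

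Static environments are treated in Section~\ref{s:static}. We also show there that the quenched invariance principle holds under \eqref{e:moments} with $p=q=1$. To our knowledge, this was known only for $d=2$ \cite{Bis}, and for a periodic analogue \cite{BM}. For $d\ge3$, the conditions $1/p+1/q<2/d$ and then $1/p+1/q<2/(d-1)$ were obtained in \cite{ADS15} and \cite{BS20}. The result fails for $p,q<1$ \cite{BBT}.

Section~\ref{s:dyn} concerns dynamic environments, in which the conductances may vanish. In the range $q>d/2$ covered by \cite{MO}, we bound $\sup_x p_{0,t}(0,x)$ uniformly in time. This confirms a prediction made in \cite[Remark~5.2]{MO} about the exclusion process. Section~\ref{s:traps} contains the counterexamples.

\subsection{Notation}

We work on a probability space with a measurable, measure-preserving action $(\theta_{t,x})$ of $\R\times\Z^d$. A \emph{stationary field} is a function of the form $F_t(x)=F_0(0)\circ\theta_{t,x}$, and we write $\E[F]=\E[F_0(0)]$. Stationary fields on edges are defined similarly. An \emph{environment} is a stationary field $a_t(e)\in[0,\infty)$ on the nearest-neighbour edges, almost surely locally integrable in time. It is \emph{static} if the time shifts act trivially. We set
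$$
L_tf(x)=\sum_{y\sim x}a_t(\{x,y\})\,(f(y)-f(x)).
$$
A \emph{solution} is a non-negative function $v$, locally absolutely continuous in time, that vanishes outside of some finite set $U$ and satisfies $\partial_tv=L_tv$ in $U$. For $x\in U$, we let $p^U_{s,t}(x,\cdot)$ be the solution in $U$ equal to $\1_{\{x\}}$ at time $s$. As $U\uparrow\Z^d$, it increases to the transition probability $p_{s,t}(x,\cdot)$ of the (minimal) walk. We therefore only prove bounds on $p^U$, uniformly in $U$. In the static case, we write $p_t=p_{0,t}$, and we have $p_{2t}(0,0)=\mcl E_t$.

We write $B_r=\{-r,\ldots,r\}^d$, $\na f(e)$ for the increment of $f$ along the edge $e$ (with a fixed orientation), and $\|\cdot\|_p$ for the norms of $\ell^p$. For $h\ge0$ and $\delta>0$, we define the truncations
$$
T_{h,\delta}(z)=(z-h)_+\wedge\delta,\qquad T_h=T_{h,h}.
$$
Constants $C$ and $c$ depend only on $d$ and on the exponents involved, unless a subscript indicates otherwise.

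\section{Anchored level-set inequalities}
\label{s:level}

If $v$ is a solution and $\Phi$ is a convex $C^1$ function with $\Phi(0)=\Phi'(0)=0$, then
$$
\frac{d}{dt}\sum_x\Phi(v_t(x))=-\sum_e a_t\,\na v_t\,\na\Phi'(v_t)\,(e)\le0.
$$
Hence $\|(v_t-h)_+\|_1$ and $\|v_t\|_p$ are non-increasing in $t$, for $h\ge0$ and $p\in[1,\infty]$. Choosing $\Phi'=T_{h,\delta}$ gives
\begin{equation}
\label{e:dissip}
\int_t^\infty\|\sqrt{a_s}\,\na T_{h,\delta}v_s\|_2^2\,\d s\le\int_t^\infty\sum_e a_s\,\na v_s\,\na T_{h,\delta}v_s\,\d s\le\delta\,\|(v_t-h)_+\|_1 .
\end{equation}
To allow for vanishing conductances, we use a variant of the notion of moderation of \cite{MO}.

\begin{defi}
\label{d:mod}
Let $w$ be a stationary field on edges with values in $(0,\infty)$. The environment is \emph{$w$-moderate} if almost surely, for every solution $v$ on an interval $[t,\infty)$ and every $0<\delta\le h$,
\begin{equation}
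\label{e:mod}
\int_t^\infty\|w_s\na T_{h,\delta}v_s\|_2^2\,\d s\le\delta\,\|(v_t-h+\delta/2)_+\|_1 .
\end{equation}
When we speak of a \emph{static} $w$-moderate environment, we require that $\|w\na f\|_2\le\|\sqrt a\,\na f\|_2$ for every finitely supported $f$; this implies \eqref{e:mod}, by \eqref{e:dissip}. We set
$$
\kappa_t(x)=1+\sum_{e\ni x}w_t(e)^{-2}.
$$
\end{defi}

By \eqref{e:dissip}, every positive environment is $\sqrt a$-moderate. For this choice of $w$, and for $q>0$, the condition $\E[\kappa^q]<\infty$ means that $\E[a(e)^{-q}]<\infty$ for every $e$.

\begin{defi}
For an integrable stationary field $F\ge0$, we define
\begin{equation}
\label{e:defM}
\Ma F=\sup_{U,h,\tau}\ \frac{\int_0^\tau\sum_x\big(p^U_{0,t}(0,x)-h\big)_+F_t(x)\,\d t}{\int_0^\tau\sum_x\big(p^U_{0,t}(0,x)-h\big)_+\,\d t},
\end{equation}
where $U$ ranges over finite sets containing $0$, $h\in[0,1)$ and $\tau>0$.
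\end{defi}

By continuity, the supremum can be restricted to a countable set. Proposition~\ref{p:max} states that, in any environment,
\begin{equation}
\label{e:weak}
\P[\Ma F>\lambda]\le\E[F]/\lambda\qquad(\lambda>0).
\end{equation}
In the rest of this section, the environment is $w$-moderate and $\E[\kappa]<\infty$. We write $\M=\Ma\kappa\in[1,\infty)$.

\begin{thm}[Anchored level-set inequalities]
\label{t:level}
Let $F\ge0$ be an integrable stationary field, let $U\ni0$ be finite, and let $u_t=p^U_{0,t}(0,\cdot)$. For every $h>0$,
\begin{equation}
\label{e:para}
\int_0^\infty\sum_{x:\,u_t(x)>h}F_t(x)\,\d t\le C\,(\Ma F)\,\M\,h^{-1-\frac2d}.
\end{equation}
If moreover the environment is static and $d\ge3$, then $G=\int_0^\infty u_t\,\d t$ satisfies
\begin{equation}
\label{e:ell}
\sum_{x:\,G(x)>h}F(x)\le C\,(\Ma F)\,(\M/h)^{\frac d{d-2}}.
\end{equation}
\end{thm}

\begin{rem}
The range of the anchored Nash inequality of \cite[Theorem~2.1]{MO} cannot be extended. That inequality bounds $\|f\|_2$ by $\|w\na f\|_2^\alpha\,\|f\|_1^\beta\,\|(1\vee|x|)^{m/2}f\|_2^\gamma$, with $2\alpha=d\beta+m\gamma$ and $\beta>0$. The constant depends on the averages of $w^{-2q}$ over the boxes $B_r$. Take $f=\1_{\{x\}}$, with $w^2=|x|^{-d/q}$ on the edges containing $x$ and $w=1$ elsewhere. Letting $|x|\to\infty$ forces $\alpha d/q\le m\gamma<2\alpha$, and thus $q>d/2$. To go further, one must use the fact that a deep trap is hard to enter.
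\end{rem}

The only functional inequality we need is the isoperimetric inequality $\|f\|_{d/(d-1)}\le C\|\na f\|_1$, valid for finitely supported $f$. We apply it to $T_{h,\delta}f$, whose gradient vanishes on edges that do not touch $\{f>h\}$. By the Cauchy--Schwarz inequality, we get that for every finitely supported $f\ge0$ and every $t$,
\begin{equation}
\label{e:iso}
\delta\,|\{f>h+\delta\}|^{1-\frac1d}\le C\,\|w_t\na T_{h,\delta}f\|_2\Big(\sum_{f>h}\kappa_t\Big)^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:level}]
In both cases, we first compare the weight $F$ with the weight $1$. We then close the estimate by choosing $F=\kappa$.

\step{1} We prove \eqref{e:para}. Fix $\tau<\infty$, and let
$$
J(h)=\int_0^\tau|\{u_t>h\}|\,\d t,\qquad S=\sup_{h>0}h^{1+\frac2d}J(h).
$$
Since $U$ is finite and $u\le1$, we have $S<\infty$. By the definition of $\Ma$,
\begin{equation}
\label{e:compare}
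\int_0^\tau\sum_{u_t>h}F_t\,\d t\le\frac2h\int_0^\tau\sum_x\Big(u_t-\frac h2\Big)_+F_t\,\d t\le\frac{2\,\Ma F}h\int_{h/2}^\infty J\le C\,(\Ma F)\,S\,h^{-1-\frac2d}.
\end{equation}
We have $|\{u_t>2h\}|\le1/h$, and $\int_0^\infty\|w_t\na T_hu_t\|_2^2\,\d t\le h$ by \eqref{e:mod}. Using \eqref{e:iso}, the Cauchy--Schwarz inequality in time, and \eqref{e:compare} with $F=\kappa$, we obtain
$$
hJ(2h)\le h^{-\frac1d}\int_0^\tau h\,|\{u_t>2h\}|^{1-\frac1d}\,\d t\le Ch^{-\frac1d}\,h^{\frac12}\big(\M S\,h^{-1-\frac2d}\big)^{\frac12}.
$$
Hence $S\le C(\M S)^{1/2}$, that is, $S\le C\M$. We insert this in \eqref{e:compare} and let $\tau\to\infty$.

\step{2} We prove \eqref{e:ell}. Since $w>0$, the operator $-L$ with Dirichlet conditions outside of $U$ is positive definite. So $G$ is finite, solves $-LG=\1_{\{0\}}$ in $U$, and is maximal at the origin. Let $\gamma=d/(d-2)$, $J(h)=|\{G>h\}|$ and $S=\sup_hh^\gamma J(h)<\infty$.

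If $U'=\{G>h/2\}$ is not empty, then it contains $0$. By the maximum principle, $G'=\int_0^\infty p^{U'}_t(0,\cdot)\,\d t$ satisfies $0\le G-G'\le h/2$. Using \eqref{e:defM} with the set $U'$, the level $0$ and $\tau\to\infty$, and then the fact that $\gamma>1$, we get
\begin{equation}
\label{e:compare2}
\sum_{G>h}F\le\frac2h\sum_xFG'\le\frac{2\,\Ma F}h\sum_{G>h/2}G\le C\,(\Ma F)\,S\,h^{-\gamma}.
\end{equation}
Moreover, $\|w\na T_hG\|_2^2\le\sum_ea\,\na G\,\na T_hG=T_hG(0)\le h$. By \eqref{e:iso} and \eqref{e:compare2},
$$
J(2h)^{2-\frac2d}\le C\M S\,h^{-\gamma-1}.
$$
Since $\gamma+1=\gamma(2-2/d)$, this yields $S^{2-2/d}\le C\M S$, that is, $S\le C\M^\gamma$.
\end{proof}

We now turn level-set bounds into energy estimates. For $\gamma>1$, we define
$$
q_\gamma=\frac d4(2-\gamma),\qquad Y_j=2^{j(q_\gamma-1)}\,\Ma\big(\kappa\1_{\kappa>2^j}\big),\qquad \mcl Y_\gamma=\sum_{j=0}^\infty Y_j^{2/\gamma}.
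$$
Note that $Y_0=\M$, since $\kappa>1$. The two exponents in Theorem~\ref{t:level} correspond to
$$
q_{1+\frac2d}=\frac{d-2}4\qquad\text{and}\qquad q_{\frac d{d-2}}=\frac{d(d-4)}{4(d-2)}.
$$

\begin{prop}[Energy estimate]
\label{p:energy}
Let $\gamma>1$, $A\ge1$ and $t>0$. Let $v$ be a solution on $[t,\infty)$ with $\|v_t\|_1\le1$. Assume that for every $h>0$ and every $F$ of the form $\kappa\1_{\kappa>2^j}$, $j\ge0$,
\begin{equation}
\label{e:hyp}
\frac1t\int_t^{2t}\sum_{v_s>h}F_s\,\d s\le A\,(\Ma F)\,t^{d/2}\,(t^{d/2}h)^{-\gamma}.
\end{equation}
Then for every $\eps\in(0,1)$,
$$
\|v_{2t}\|_2^2\le\eps\,\|v_t\|_2^2+C_\eps\,A^{2/\gamma}\,\mcl Y_\gamma\,t^{-d/2}.
$$
\end{prop}

\begin{proof}
Let $\eta_0>0$, to be chosen in Step 3. We consider the levels $h=t^{-d/2}\eta$, where $\eta\in\{2^k\eta_0:k\ge0\}$. We write $\alpha=1-1/d$, denote by $\langle\cdot\rangle$ the average over $s\in[t,2t]$, and set
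$$
V_\eta=t^{-d/2}\big\langle|\{v_s>h\}|^\alpha\big\rangle^{1/\alpha},\qquad W_\eta=t^{-d/2}\,h^{-1}\|(v_t-h/4)_+\|_1 .
$$

\step{1} We show that
\begin{equation}
\label{e:sums}
t^{d/2}\|v_{2t}\|_2^2\le2\eta_0+C\sum_\eta\eta^2V_\eta,\qquad\sum_\eta\eta^2W_\eta\le8\,t^{d/2}\|v_t\|_2^2 .
\end{equation}
The second inequality follows from $\sum_hh\,(z-h/4)_+\le8z^2$. For the first one, let $N(h)=\|(v_{2t}-h)_+\|_1\le1$. Then
$$
\|v_{2t}\|_2^2=2\int_0^\infty N\le2t^{-d/2}\eta_0+2\sum_hhN(h).
$$
For every $s\in[t,2t]$, we have $N(h)\le\|(v_s-h)_+\|_1\le\sum_{k\ge0}2^kh\,|\{v_s>2^kh\}|$. Raising this to the power $\alpha<1$ and averaging in $s$ gives
$$
\big(t^{d/2}hN(h)\big)^\alpha\le\sum_{k\ge0}2^{-k\alpha}\big((2^k\eta)^2V_{2^k\eta}\big)^\alpha .
$$
We conclude by Minkowski's inequality in $\ell^{1/\alpha}$.

\step{2} We apply \eqref{e:iso} with the truncation $T_{h/2}$, average in $s$, and use the Cauchy--Schwarz inequality and \eqref{e:mod}. This gives
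$$
V_\eta^{2-\frac2d}\le C\,W_\eta\,t^{-d/2}\Big\langle\sum_{v_s>h/2}\kappa_s\Big\rangle .
$$
We split the sum according to whether $\kappa_s\le2^j$ or not. For the first part, which is empty if $j=0$, we use $|\{v_s>h/2\}|\le4t^{d/2}W_\eta$. For the second part, we use \eqref{e:hyp}. Let $I$ be the set of $\eta$ such that $V_\eta>\eps W_\eta$. We obtain that for every $\eta\in I$ and $j\ge0$,
\begin{equation}
\label{e:split}
V_\eta^{1-\frac2d}\le C_1\eps^{-2}\Big(2^j\,V_\eta\,\1_{j\ge1}+A\,2^{-j(q_\gamma-1)}\,Y_j\,\eta^{-\gamma}\Big).
\end{equation}

\step{3} We choose $\eta_0=C_2(A\M)^{1/\gamma}$, where $C_2$ is large in terms of $d$, $\gamma$ and $\eps$. With $j=0$, \eqref{e:split} gives $V_\eta^{1-2/d}\le C_1\eps^{-2}C_2^{-\gamma}$ for $\eta\in I$. If $d=2$, we can thus ensure that $I$ is empty. If $d\ge3$, we can ensure that $V_\eta$ is small enough that some integer $j=j(\eta)\ge0$ satisfies
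$$
2^j\le\frac{\eps^2}{2C_1}\,V_\eta^{-2/d}<2^{j+1}.
$$
For this $j$, the first term on the right side of \eqref{e:split} can be absorbed, and $2^{-j(q_\gamma-1)}\le C_\eps V_\eta^{2(q_\gamma-1)/d}$. Since $1-2q_\gamma/d=\gamma/2$, we get $V_\eta^{\gamma/2}\le C_\eps AY_j\eta^{-\gamma}$, that is,
$$
\eta^2V_\eta\le C_\eps\,(AY_{j(\eta)})^{2/\gamma}.
$$
Among the $\eta\in I$ with a given value of $j(\eta)$, the numbers $V_\eta$ agree up to a factor $2^{d/2}$. The sum of $\eta^2V_\eta$ over these dyadic levels is therefore at most a constant times its largest term. Hence,
$$
\sum_\eta\eta^2V_\eta\le\eps\sum_\eta\eta^2W_\eta+C_\eps A^{2/\gamma}\mcl Y_\gamma .
$$
Since also $\eta_0\le C_2A^{2/\gamma}\mcl Y_\gamma$, the result follows from \eqref{e:sums}, after renaming $\eps$.
\end{proof}

\begin{lem}
\label{l:tail}
Assume that $q_\gamma<1$; or that $q_\gamma=1$ and $\E[\kappa\log\kappa]<\infty$; or that $q_\gamma>1$ and $\E[\kappa^{q_\gamma}]<\infty$. Then $\sup_{y>0}y\,\P[\mcl Y_\gamma^{\gamma/2}>y]<\infty$.
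\end{lem}

\begin{proof}
If $q_\gamma<1$, then $\mcl Y_\gamma\le C\M^{2/\gamma}$, and \eqref{e:weak} applies. Otherwise, $r=2/\gamma>1$, and the numbers $m_j=2^{j(q_\gamma-1)}\E[\kappa\1_{\kappa>2^j}]$ are summable by assumption. By \eqref{e:weak}, we have $\P[Y_j>y]\le m_j/y$, so $\E[(Y_j\wedge y)^r]\le Cm_jy^{r-1}$. Therefore,
\[
\P\Big[\sum_jY_j^r>y^r\Big]\le\sum_j\P[Y_j>y]+y^{-r}\sum_j\E[(Y_j\wedge y)^r]\le\frac Cy\sum_jm_j.\qedhere
\]
\end{proof}

\section{Static environments}
\label{s:static}

\begin{thm}[Upper bound for static environments]
\label{t:static}
Let $a$ be a static $w$-moderate environment with $\E[\kappa^{\qs}]<\infty$. There exists a random variable $\mcl X$, with a finite moment of some positive order, such that for every $t>0$,
$$
p_t(0,0)\le\frac{\mcl X}{t^{d/2}}.
$$
In particular, this holds whenever $\E[a(e)^{-\qs}]<\infty$ for every edge $e$.
\end{thm}

\begin{proof}
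The case $d=2$ is contained in Theorem~\ref{t:dyn} below, whose proof does not use the present section. Let $d\ge3$ and $\gamma=d/(d-2)$, and let $u$ and $G$ be as in Theorem~\ref{t:level}. Given $t>0$, we consider the solution
$$
v_s=\frac1t\int_0^tu_{s+r}\,\d r\le\frac Gt .
$$
Since $\frac d2(1-\gamma)=-\gamma$, inequality \eqref{e:ell} shows that \eqref{e:hyp} holds with $A=C\M^\gamma$. We have $\|v_t\|_2\le\|u_t\|_2$. Moreover, $p^U_s(0,0)=\|u_{s/2}\|_2^2$ is non-increasing in $s$, so
$$
\|v_{2t}\|_2^2=\frac1{t^2}\int_0^t\!\!\int_0^tp^U_{4t+r+r'}(0,0)\,\d r\,\d r'\ge\|u_{3t}\|_2^2 .
$$
Proposition~\ref{p:energy} with $\eps=3^{-d/2}/2$ thus gives
$$
(3t)^{d/2}\|u_{3t}\|_2^2\le\tfrac12\,t^{d/2}\|u_t\|_2^2+C\M^2\mcl Y_\gamma .
$$
The supremum of $t^{d/2}\|u_t\|_2^2$ over $t\le\tau$ is finite for every $\tau$, and is therefore at most $2C\M^2\mcl Y_\gamma$. We may take $\mcl X$ to be a multiple of $\M^2\mcl Y_\gamma$. We have $q_\gamma\le3/4$ if $d\le6$, and $q_\gamma=\qs>1$ if $d\ge7$. The integrability of $\mcl X$ thus follows from \eqref{e:weak} and Lemma~\ref{l:tail}.
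\end{proof}

Theorem~\ref{t:level} holds for arbitrary sets $U$, so it can be applied to the walk killed where the corrector is large. This leads to the following result. We denote by $\mathbf P$ and $\mathbf E$ the law and expectation of the walk $X$ started at $0$, in a fixed environment. For a related use of heat kernel estimates, through Nash's entropy argument, see \cite{Toth}.

\begin{thm}[Quenched invariance principle]
\label{t:qip}
Let $a$ be a static ergodic environment with $\E[a(e)+a(e)^{-1}]<\infty$ for every $e$. For almost every environment, the process $(n^{-1}X_{n^2t})_{t\ge0}$ converges in law under $\mathbf P$, in the Skorokhod topology, to a Brownian motion with a deterministic non-degenerate covariance matrix.
\end{thm}

\begin{proof}
We use the following standard facts, which hold under these assumptions; see \cite[Section~2]{ADS15} or \cite{Bis}. The walk does not explode, and there is a corrector $\chi:\Z^d\to\R^d$, with $\chi(0)=0$ and a stationary gradient, such that:
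\begin{enumerate}
\item[(a)] the conclusion of the theorem holds for the martingale $X_t-\chi(X_t)$;
\item[(b)] there are bounded stationary fields $\phi_k$ such that the fields $F_k(x)=\sum_{e\ni x}a(e)\,|\na(\chi-\phi_k)(e)|^2$ satisfy $\E[F_k]\le4^{-k}$.
\end{enumerate}
By \eqref{e:weak} and the Borel--Cantelli lemma, $\Ma F_k\to0$ almost surely. We take $w=\sqrt a$.

Fix integers $R$ and $k$, and $\delta>0$. Let $f=|\chi-\phi_k+\phi_k(0)|$, $\tau=Rn^2$, and
$$
U=\{x\in B_{Rn}:f(x)\le\delta n\}.
$$
Let $\sigma$ be the exit time from $U$, and $u_t=p^U_t(0,\cdot)$. Since $f(0)=0$, Dynkin's formula gives
$$
\mathbf E[f(X_{\tau\wedge\sigma})]=\int_0^\tau\sum_xu_t\,Lf\,\d t=-\int_0^\tau\sum_ea\,\na u_t\,\na f\,\d t .
$$
We decompose $u=T_{0,h_0}u+\sum_{j\ge0}T_{h_j}u$, where $h_j=2^jn^{-d}$. By the Cauchy--Schwarz inequality and \eqref{e:dissip}, the first term contributes at most $(h_0\,\tau\sum_{B_{Rn}}F_k)^{1/2}$. By \eqref{e:para}, the term $T_{h_j}u$ contributes at most
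$$
h_j^{1/2}\Big(\int_0^\infty\sum_{u_t>h_j}F_k\,\d t\Big)^{1/2}\le C\,(\M\,\Ma F_k)^{1/2}\,h_j^{-1/d}.
$$
Summing over $j$ and using the ergodic theorem, we get
$$
\limsup_{n\to\infty}\frac1n\,\mathbf E[f(X_{\tau\wedge\sigma})]\le C_R\,\big(\E[F_k]+\M\,\Ma F_k\big)^{1/2}.
$$

Let $\sigma_n$ be the exit time from $B_{Rn}$. If $f(X_t)>\delta n$ for some $t\le\tau\wedge\sigma_n$, then $f(X_{\tau\wedge\sigma})>\delta n$. Also, $|\chi|\le f+2\sup|\phi_k|$. We apply Markov's inequality, and let $n$ and then $k$ tend to infinity. This shows that almost surely, for every $R$,
\begin{equation}
\label{e:corr}
\frac1n\sup_{t\le Rn^2\wedge\sigma_n}|\chi(X_t)|\xrightarrow[n\to\infty]{}0\qquad\text{in $\mathbf P$-probability}.
\end{equation}
Now fix $t_0$ and let $R\ge t_0$. If $\sigma_n\le t_0n^2$ and the left side of \eqref{e:corr} is at most $1$, then $|X_t-\chi(X_t)|\ge(R-1)n$ for some $t\le t_0n^2$. By (a), $\limsup_n\mathbf P[\sigma_n\le t_0n^2]$ therefore tends to $0$ as $R\to\infty$. Hence $n^{-1}\sup_{t\le t_0n^2}|\chi(X_t)|\to0$ in $\mathbf P$-probability, and we conclude by (a).
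\end{proof}

\section{Dynamic environments}
\label{s:dyn}

\begin{thm}[Energy bound for dynamic environments]
\label{t:dyn}
Let $a$ be a $w$-moderate environment with $\E[\kappa^{\qd}]<\infty$. If $d=6$, assume also that $\E[\kappa\log\kappa]<\infty$. There exists a random variable $\mcl X$, with a finite moment of some positive order, such that for every $t>0$,
$$
\mcl E_t\le\frac{\mcl X}{t^{d/2}}.
$$
\end{thm}

\begin{proof}
Let $\gamma=1+2/d$ and $u_t=p^U_{0,t}(0,\cdot)$. By \eqref{e:para}, the solution $u$ satisfies \eqref{e:hyp} for every $t$, with $A=C\M$. Proposition~\ref{p:energy} gives
$$
(2t)^{d/2}\|u_{2t}\|_2^2\le\tfrac12\,t^{d/2}\|u_t\|_2^2+C\M^{2/\gamma}\mcl Y_\gamma .
$$
As in the static case, it follows that $t^{d/2}\|u_t\|_2^2\le2C\M^{2/\gamma}\mcl Y_\gamma$. Since $q_\gamma=(d-2)/4$, Lemma~\ref{l:tail} applies.
\end{proof}

For $q>d/2$, we obtain a pointwise bound, for static and dynamic environments alike.

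\begin{thm}[Pointwise bound]
\label{t:sup}
Let $q>d/2$, and let $a$ be a $w$-moderate environment with $\E[\kappa^q]<\infty$. Then
$$
\mcl X:=\sup_{t>0,\ x\in\Z^d}t^{d/2}p_{0,t}(0,x)\le C\,\big(\Ma(\kappa^q)\big)^{\frac d{2q}}.
$$
In particular, $\P[\mcl X>y]\le C\,\E[\kappa^q]\,y^{-2q/d}$ for every $y>0$.
\end{thm}

\begin{proof}
Let $\mcl N=(\Ma(\kappa^q))^{1/q}$. By Jensen's inequality, $\M\le\mcl N$. Let $u_t=p^U_{0,t}(0,\cdot)$, fix $t>0$, and set $H=\|u_t\|_\infty$ and $h=2^{-d/2-2}H$. It suffices to show that
\begin{equation}
\label{e:alt}
\|u_{2t}\|_\infty\le2h\qquad\text{or}\qquad t\,h^{2/d}\le C\mcl N.
\end{equation}
Indeed, this gives $(2t)^{d/2}\|u_{2t}\|_\infty\le\frac12t^{d/2}\|u_t\|_\infty+C\mcl N^{d/2}$, and we conclude as before.

Let $h_j=(2-2^{-j})h$, $\delta_j=2^{-j-2}h$ and $\tau_j=2^{-j-1}t$, so that $h_{j+1}=h_j+2\delta_j$. By \eqref{e:para},
$$
\Theta:=\int_0^\infty\sum_{u_s>h}\kappa_s^q\,\d s\le C\mcl N^{q+1}h^{-1-\frac2d}.
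$$
We construct times $t=t_0\le t_1\le\cdots\le2t$, and write $V_j=|\{u_{t_j}>h_j\}|$. Given $t_j$, note that $\|(u_{t_j}-h_j)_+\|_1\le HV_j$. By \eqref{e:mod} and Markov's inequality, we can choose $s=t_{j+1}\in[t_j,t_j+\tau_j]$ such that
$$
\|w_s\na T_{h_j+\delta_j,\delta_j}u_s\|_2^2\le\frac{3\delta_jHV_j}{\tau_j}\qquad\text{and}\qquad\sum_{u_s>h}\kappa_s^q\le\frac{3\Theta}{\tau_j}.
$$
We also have $|\{u_s>h_j+\delta_j\}|\le HV_j/\delta_j$. By \eqref{e:iso} and H\"older's inequality,
$$
\delta_j^2\,V_{j+1}^{2-\frac2d}\le C\,\frac{\delta_jHV_j}{\tau_j}\Big(\frac\Theta{\tau_j}\Big)^{\frac1q}\Big(\frac{HV_j}{\delta_j}\Big)^{1-\frac1q}.
$$
In terms of $y_j=hV_j$, this implies
$$
y_{j+1}^{2-\frac2d}\le C\,16^j\Big(\frac{\mcl N}{t\,h^{2/d}}\Big)^{1+\frac1q}y_j^{2-\frac1q},\qquad y_0\le1 .
$$
Define $\rho\in(0,1)$ by $\rho^{2/d-1/q}=1/16$. If $th^{2/d}/\mcl N$ exceeds a sufficiently large constant, then $y_j\le\rho^j$ for every $j$, by induction. The integer $V_j$ then vanishes for some $j$, and $\|u_{2t}\|_\infty\le\|u_{t_j}\|_\infty\le2h$. This proves \eqref{e:alt}.
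\end{proof}

We now check that the weights constructed in \cite[Proposition~4.6]{MO} are admissible in the sense of Definition~\ref{d:mod}. Estimates of this kind for nonlinear functions of a solution also appear in \cite{BR}.

\begin{prop}[Time-averaged weights]
\label{p:crit}
Assume that $a\le1$, and let $k:\R_+\to\R_+$ satisfy $\int_0^\infty(1+r^2)\,k_r\,\d r<\infty$. There exists $c_k>0$ such that \eqref{e:mod} holds for
$$
w_t^2=c_k\int_0^\infty k_r\,a_{t+r}\,\d r .
$$
\end{prop}

\begin{proof}
Let $v$ be a solution, $T=T_{h,\delta}$, and $\Gamma_s=a_s\,\na v_s\,\na T_{h-\delta/2,2\delta}v_s$. Then $a_s(\na Tv_s)^2\le\Gamma_s$, and by \eqref{e:dissip},
\begin{equation}
\label{e:Gamma}
\int_t^\infty\|\Gamma_s\|_1\,\d s\le2\delta\,\|(v_t-h+\delta/2)_+\|_1 .
\end{equation}
If $v_s(x)\in[h,h+\delta]$ and $e\ni x$, then $\Gamma_s\ge a_s|\na v_s|\,(|\na v_s|\wedge\frac\delta2)$ on $e$. Since $a\le1$, this gives $a_s|\na v_s|\le\Gamma_s^{1/2}+2\Gamma_s/\delta$ on $e$. By the chain rule,
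$$
|Tv_{s+r}(x)-Tv_s(x)|\le\delta\wedge\sum_{e\ni x}\int_s^{s+r}\Big(\Gamma_{s'}^{1/2}+\frac{2\Gamma_{s'}}\delta\Big)(e)\,\d s'.
$$
Using $(\delta\wedge(y+z))^2\le2y^2+2\delta z$, we get $\|Tv_{s+r}-Tv_s\|_2^2\le C(1+r)\int_s^{s+r}\|\Gamma_{s'}\|_1\,\d s'$. Hence,
$$
\sum_ea_{s+r}(\na Tv_s)^2\le2\|\Gamma_{s+r}\|_1+C(1+r)\int_s^{s+r}\|\Gamma_{s'}\|_1\,\d s'.
$$
We integrate over $s\ge t$ and against $k_r\,\d r$, and conclude by \eqref{e:Gamma}.
\end{proof}

\begin{cor}[The exclusion process]
Consider the symmetric simple exclusion process on $\Z^d$, in equilibrium at a density less than $1$. Let $a_t(e)=1$ if both endpoints of $e$ are empty at time $t$, and $a_t(e)=0$ otherwise. Then $\sup_{t,x}t^{d/2}p_{0,t}(0,x)$ has finite moments of every order.
\end{cor}

\begin{proof}
Define $w$ as in Proposition~\ref{p:crit}, with $k_r=(1+r)^{-4}$. It is shown in \cite[proof of Theorem~5.1]{MO} that $w_0(e)^{-1}$ has finite moments of every order. We apply Theorem~\ref{t:sup} with $q$ arbitrarily large.
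\end{proof}

\section{Environments with traps}
\label{s:traps}

We finally show that none of the exponents above can be lowered. The trapping mechanism in Step 2 below goes back to \cite{BBHK}. That traps obstruct pointwise bounds for $q<d/2$ was observed in \cite{ADS16,BS22}.

\begin{thm}[Optimality of the exponents]
\label{t:sharp}
Let $q>0$. In each of the following cases, there exists an ergodic environment with $a\le1$ and $\E[a(e)^{-q}]<\infty$ for every $e$, for which the stated property holds almost surely.
\begin{enumerate}
\item[(i)] If $q<\qs$, the environment is static and $\sup_tt^{d/2}p_t(0,0)=\infty$.
\item[(ii)] If $q<\qd$, we have $\sup_tt^{d/2}\mcl E_t=\infty$.
\item[(iii)] If $q<d/2$, the environment is static and $\sup_{t,x}t^{d/2}p_t(0,x)=\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
It suffices to construct a stationary environment, since almost every one of its ergodic components then has the required properties. We take $a=\inf_{n\ge1}b^n$, where the $b^n$ are independent stationary fields with values in $\{\eps_n,1\}$. An edge is \emph{$n$-marked} when $b^n=\eps_n$. The field $b^n$ depends on an integer scale $r=r_n$, and $\pi_n$ denotes an upper bound on the probability that a given edge is $n$-marked. In each construction, $\eps_n$, $\pi_n$ and $\pi_n\eps_n^{-q}$ are constant multiples of negative powers of $r_n$. We will have $r_n\ge e^n$, so that $\E[a(e)^{-q}]\le1+\sum_n\pi_n\eps_n^{-q}<\infty$.

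Let $p^n$ be the heat kernel of the uniformly elliptic environment $a^n=1\wedge\min_{m<n}b^m$, and let $Q_r=\{0,\ldots,r-1\}^d$. The Nash--Aronson estimates (see \cite{Del}, \cite[Appendix~B]{GOS} and \cite{DD}) provide $c_n>0$, depending only on $d$ and $\eps_1,\ldots,\eps_{n-1}$, such that
\begin{equation}
\label{e:lower}
p^n_{0,s}(0,x)\ge c_nr^{-d}\qquad(r\ge1,\ x\in Q_r,\ r^2/2\le s\le2r^2),
\end{equation}
and, in the static case with $d\ge3$,
\begin{equation}
\label{e:green}
\int_0^\infty p^n_s(y,x)\,\d s\le c_n^{-1}(1+|x-y|)^{2-d}.
\end{equation}
We choose the scales inductively, growing so fast that $r_n\ge\exp(n+1/c_n)$ and $\sum_{m>n}\pi_m\le r_n^{-2d}$. In each case, we prove a lower bound at a time $t_n$, on an event whose probability tends to $1$ with $n$. Almost surely, infinitely many of these events occur.

\step{1} \emph{Walls.} We prove the three statements for $q<1$. Fix $\delta>0$ with $(1+2\delta)q<1$. Partition $\Z^d$ into translates of $Q_r$, with a uniformly random shift, and mark the edges joining different cubes. Let $\pi_n=1/r$, $\eps_n=r^{-1-2\delta}$ and $t_n=r^{2+\delta}$.

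By symmetry of $p_s$ and stationarity, $\E[\sum_xp_s(0,x)F(x)]=\E[F]$ for every stationary $F\ge0$. The mean number of jumps across $n$-marked edges before time $t_n$ is thus at most $2d\,t_n\pi_n\eps_n=2d\,r^{-\delta}$. With probability tending to $1$, the measure $p_{t_n}(0,\cdot)$ therefore gives mass at least $1/2$ to a single cube. In that case,
$$
p_{2t_n}(0,0)=\mcl E_{t_n}\ge\tfrac14r^{-d}=\tfrac14\,r^{\delta d/2}\,t_n^{-d/2}.
$$

\step{2} \emph{Static traps.} Let $d\ge3$ and $q<q'<d/2$. Let $\xi$ be uniform in $Q_r$, and mark the edges touching $\xi+r\Z^d$. Let $\pi_n=2r^{-d}$, $t_n=r^{d/q'}$ and $\eps_n=1/t_n$.

Let $X$ be the walk in $a^n$, with law $\mathbf P$. Let $\sigma$ be the first time at which it visits an endpoint of an edge that is $m$-marked for some $m\ge n$. The walk is independent of these marks, and visits on average at most $1+2dr^2$ sites by time $r^2$. Hence $\E[\mathbf P[\sigma\le r^2]]\le Cr^{2-d}$. With probability tending to $1$, we thus have $\mathbf P[\sigma\le r^2]\le r^{-1/2}$, and no edge within distance $r$ of $\xi$ is $m$-marked for any $m>n$.

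On this event, $X_\sigma$ is either a neighbour of $\xi$ or at distance at least $r/2$ from $\xi$. By \eqref{e:lower}, the strong Markov property and \eqref{e:green},
$$
\frac{c_n}2\,r^{2-d}\le\int_0^{r^2}p^n_s(0,\xi)\,\d s\le c_n^{-1}\Big(\mathbf P[\sigma\le r^2,\ X_\sigma\sim\xi]+Cr^{2-d}\,r^{-1/2}\Big).
$$
For large $n$, it follows that $\mathbf P[\sigma\le r^2,\ X_\sigma\sim\xi]\ge c_n^2r^{2-d}/4$.

The walks in $a$ and in $a^n$ have the same law up to time $\sigma$. From a neighbour of $\xi$, the walk in $a$ jumps to $\xi$ within one unit of time with probability at least $e^{-2d}/t_n$. It then stays there for a time $t_n$ with probability at least $e^{-2d}$. Since $t_n\ge r^2+1$ for large $n$,
$$
p_{t_n}(0,\xi)\ge c\,c_n^2\,\frac{r^{2-d}}{t_n}=c\,c_n^2\,t_n^{-1-q'(d-2)/d}.
$$
We have $c_n\ge1/\log r$ and $1+q'(d-2)/d<d/2$, which proves (iii). If $d\ge7$ and $q<\qs$, we choose $q'<\qs$, so that $1+q'(d-2)/d<d/4$. Since $p_{2t_n}(0,0)\ge p_{t_n}(0,\xi)^2$, this proves (i).

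\step{3} \emph{Closing traps.} It remains to prove (ii) when $1\le q<(d-2)/4$. Fix $q'\in(q,(d-2)/4)$, and let
$$
t_n=r^{(d+2)/(1+q')},\qquad\eps_n=1/t_n .
$$
Note that $t_n/r^4$ is a positive power of $r$. Let $\zeta$ be uniform in $[r^2,2r^2)$ and let $(\xi_k)_{k\in\Z}$ be uniform in $Q_r$, all independent. For each $k$, we mark the edges touching $\xi_k+r\Z^d$ during the time interval $[\zeta+kr^2,\zeta+kr^2+t_n)$. This defines a stationary field, and we can take $\pi_n=2t_nr^{-d-2}=2t_n^{-q'}\le2r^{-4}$.

By Duhamel's formula,
$$
\|p_{0,\zeta}(0,\cdot)-p^n_{0,\zeta}(0,\cdot)\|_1\le2\int_0^{2r^2}\sum_xp^n_{0,s}(0,x)\sum_{e\ni x}|a_s-a^n_s|(e)\,\d s .
$$
By independence, the expectation of the right side is at most $Cr^2\sum_{m\ge n}\pi_m\le Cr^{-2}$. Both kernels on the left are independent of $\xi_0$, so
$$
\E\big|p_{0,\zeta}(0,\xi_0)-p^n_{0,\zeta}(0,\xi_0)\big|\le Cr^{-d-2}.
$$
By \eqref{e:lower}, we thus have $p_{0,\zeta}(0,\xi_0)\ge c_nr^{-d}/2$ with probability tending to $1$. A walk that is at $\xi_0$ at time $\zeta$ stays there until time $t_n$ with probability at least $e^{-2d}$. Therefore $t_n^{d/2}\mcl E_{t_n}\ge c\,c_n^2\,(t_n/r^4)^{d/2}$, which tends to infinity.
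\end{proof}

\appendix

\section{A maximal inequality}

The estimate below is a form of Hopf's maximal ergodic lemma. The principle behind it is the classical filling scheme of Chacon and Ornstein, see \cite{Kre}. It is also the principle that links the divisible sandpile to optimal stopping \cite{BPS}. Since we need it for killed and truncated kernels in time-dependent environments, we give a full proof.

\begin{prop}[Weak type estimate]
\label{p:max}
In any environment, for every integrable stationary field $F\ge0$ and every $\lambda>0$, we have $\P[\Ma F>\lambda]\le\E[F]/\lambda$.
\end{prop}

\begin{proof}
Let $E_{n,\eps}$ be the event that for some $U\subseteq B_n$ containing $0$, $h\in[0,1)$ and $\tau\le n$,
$$
\int_0^\tau\sum_x\big(p^U_{0,t}(0,x)-h\big)_+(F_t(x)-\lambda)\,\d t>\eps .
$$
These events increase to $\{\Ma F>\lambda\}$ as $n\to\infty$ and $\eps\to0$. It thus suffices to show that $\lambda\,\P[E_{n,\eps}]\le\E[F]$.

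Let $N>n$ and $\beta(z)=(z_+/\eps)\wedge1$. Let $\psi:[0,N]\times\Z^d\to\R$ vanish outside of $B_N$ and at time $N$, and solve
$$
-\partial_t\psi=L_t\psi+F-\lambda\beta(\psi)\qquad\text{in }B_N.
$$
This is a finite system of differential equations with a Lipschitz nonlinearity, so $\psi$ exists. Since $F\ge0$ and $\beta(\psi)$ is a bounded multiple of $\psi$, the maximum principle gives $\psi\ge0$. In particular, $\sum_{B_N}L_t\psi\le0$. Summing the equation over $B_N$ and integrating in time, we obtain
\begin{equation}
\label{e:mass}
\lambda\int_0^N|\{\psi_t\ge\eps\}|\,\d t\le\lambda\int_0^N\sum_{B_N}\beta(\psi_t)\,\d t\le\int_0^N\sum_{B_N}F_t\,\d t .
\end{equation}

Let $(s,y)\in[0,N-n]\times B_{N-n}$ be such that $E_{n,\eps}$ occurs in the configuration shifted by $\theta_{s,y}$. Then there are $U\subseteq B_N$, $h\in[0,1)$ and $\tau\le n$ such that $g_t=(p^U_{s,t}(y,\cdot)-h)_+$ satisfies $\int_s^{s+\tau}\sum_xg_t(F_t-\lambda)\,\d t>\eps$. For almost every $t$, we have $\partial_tg\le L_tg$ at every site. Indeed, where $g>0$, this follows from the equation for $p^U$; where $g=0$, we have $\partial_tg=0\le L_tg$ for almost every $t$. Since $\psi\ge0$, $L_t$ is symmetric and $\beta\le1$,
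$$
\frac d{dt}\sum_xg_t\psi_t\le-\sum_xg_t\,\big(F_t-\lambda\beta(\psi_t)\big)\le-\sum_xg_t\,(F_t-\lambda).
$$
Integrating over $[s,s+\tau]$ gives $\psi_s(y)\ge\sum_xg_s\psi_s>\eps$. Taking expectations in \eqref{e:mass}, we deduce that
$$
\lambda\,(N-n)\,|B_{N-n}|\ \P[E_{n,\eps}]\le N\,|B_N|\ \E[F].
$$
The result follows by letting $N\to\infty$.
\end{proof}

\end{document}
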